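\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}[1][]{\par\noindent{\sl Proof#1:}\enspace}{\quad\nobreak$\Box$\medbreak}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\sP{\mathcal{P}}
\def\eps{\epsilon}
\def\tr{{\rm Tr}}
\def\spec{{\rm spec}}
\def\dist{{\rm dist}}
\def\negl{{\rm negl}}
\def\lmax{\lambda_{\max}}
\def\lmin{\lambda_{\min}}

\begin{document}

\title{Sums of random Hermitian matrices and polynomials of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the spectrum of a Gaussian Hermitian matrix with arbitrary mean and covariance is determined, to any fixed accuracy, by its action on vector-valued polynomials of bounded degree, provided that its weak variance is polynomially small in the dimension. This gives an asymptotically exact deterministic formula for the norm and for all outliers, which remains valid when the matrix is far from its free model. Polynomial smallness cannot be relaxed. We also treat polynomials in Gaussian matrices and sums of independent bounded matrices.
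\end{abstract}

\section{Introduction}

The subject of this paper is the spectrum of the random matrix
\begin{equation}\label{eq:defZ}
Z\equiv A_0+X(g),\qquad X(x)\equiv\sum_{i=1}^n x_iA_i,
\end{equation}
where $A_0,\dots,A_n$ are deterministic $d\times d$ Hermitian matrices and $g$ is a standard Gaussian vector in $\R^n$. The {\em variance} and the {\em weak variance} of $Z$ are
$$\sigma^2\equiv\Big\|\sum_{i=1}^nA_i^2\Big\|,\qquad \sigma_*^2\equiv\max_{|u|=|v|=1}\sum_{i=1}^n|(u,A_iv)|^2.$$
One always has $\sigma/\sqrt d\leq\sigma_*\leq\sigma$.

We will look for approximate eigenvectors of $Z$ that are polynomials in $g$. Let $\sP_k$ be the space of polynomials $\psi:\R^n\to\C^d$ of degree at most $k$, with the norm $\|\psi\|_2\equiv(\E|\psi(g)|^2)^{1/2}$. For $\lambda\in\R$, define
$$\lambda_k\equiv\max_{\psi\in\sP_k,\,\|\psi\|_2=1}\E(\psi,Z\psi),\qquad r_k(\lambda)\equiv\min_{\psi\in\sP_k,\,\|\psi\|_2=1}\|(Z-\lambda)\psi\|_2.$$
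These are deterministic quantities. Our main result says that they describe the whole spectrum of $Z$, for a degree $k$ that does not grow with the dimension.

\begin{theorem}[proven in Section~\ref{sec:main}]\label{thm:main}
For all $\eps,\delta>0$ there are $k\in\N$ and $C>0$, depending only on $\eps$ and $\delta$, such that every matrix of the form (\ref{eq:defZ}) satisfies
$$\E\sup_{\lambda\in\R}\big|\dist(\lambda,\spec(Z))-r_k(\lambda)\big|\leq\delta\,(\sigma+\|A_0\|)+C\,d^{\eps}\sigma_*.$$
The same bound holds for $\E|\lmax(Z)-\lambda_k|$.
\end{theorem}

Suppose that $\sigma_*\leq d^{-c}\sigma$ for some fixed $c>0$, however small. Taking $\eps<c$, we see that the extreme eigenvalues, gaps and outliers of $Z$ are located by $r_k$ to any prescribed relative accuracy. Nothing is assumed about how the $A_i$ commute. In the Hermite basis, $\lambda_k$ and $r_k(\lambda)$ are an eigenvalue and a singular value of explicit matrices of size $d^{O(k)}$, so they can be computed in deterministic polynomial time. The theorem becomes false if $d^\eps$ is replaced by any function of the form $d^{o(1)}$ (Section~\ref{sec:remarks}).

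The general bound for such matrices is the non-commutative Khintchine inequality of Lust-Piquard and Pisier \cite{LPP}, which underlies Rudelson's theorem \cite{Rudelson} on sums of rank-one operators. Oliveira \cite{Oliveira} gave an elementary proof of it in the form
\begin{equation}\label{eq:nck}
\forall q\geq1,\quad(\E\|X(g)\|^q)^{1/q}\leq\big(\sqrt{2\ln(2d)}+c\sqrt q\,\big)\,\sigma,
\end{equation}
with $c$ universal. He asked for further assumptions under which the logarithm disappears. The weak variance was for some time conjectured to be the parameter that governs this; see \cite{vanHandel,BB}. Bandeira, Boedihardjo and van Handel \cite[Section 8]{BBvH} then showed that no bound of the form $\E\|X(g)\|\leq C\sigma+C(\ln d)^C\sigma_*$ can hold.

The known general improvements of (\ref{eq:nck}) use other parameters. After work of Tropp \cite{Tropp} and of Bandeira and Boedihardjo \cite{BB}, it was shown in \cite{BBvH} that $Z$ behaves like the free model $Z_{\rm free}\equiv A_0\otimes1+\sum_iA_i\otimes s_i$, with $s_i$ free semicircular variables, when
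$$v\equiv\max_{x\in\C^n,\,|x|=1}\|X(x)\|_{\rm HS}$$
is much smaller than $\sigma(\ln d)^{-3/2}$. Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW} recently weakened this to $v\ll\sigma(\ln d)^{-1/2}$ for the upper bound on the norm. They also introduced a smaller parameter that gives $\E\|X(g)\|\leq(2+o(1))\sigma$. All of these results have a leading term of at most $2\sigma$. Small weak variance does not force such behavior: it is compatible with any fixed large value of $\|X(g)\|/\sigma$. Sharp results outside the free regime have been obtained for particular models, such as tensor GUE models \cite{CGvH}.

The closest work to ours is \cite{BKNPW}, which also lets $Z$ act on $\sP_k$. There, as in the moment method, the link between $Z$ and $\sP_k$ loses a factor of $d^{1/2k}$, so $k$ must be at least of order $\ln d$. The point of Theorem~\ref{thm:main} is that $k$ stays bounded and no constant factor is lost.

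We deduce Theorem~\ref{thm:main} from a result on polynomials in $X(g)$ and deterministic matrices. For such a polynomial $F$, let $[F]_k$ be the compression to $\sP_k$ of the operator of multiplication by $F$. The {\em weight} of $F$ measures the size of its coefficients and is defined in Section~\ref{sec:words}.

\begin{theorem}[proven in Section~\ref{sec:main}]\label{thm:poly}
For all $\eps,\delta>0$ and $w\in\N$ there are $k,d_0\in\N$ with the following property. Assume $d\geq d_0$, $\sigma\leq1$ and $\sigma_*\leq d^{-\eps}$. Then every Hermitian word polynomial $F$ of degree and weight at most $w$ satisfies
$$\E\big|\lmax(F(g))-\lmax([F]_k)\big|\leq\delta.$$
\end{theorem}

Thus, for these models, strong convergence reduces to a statement about each fixed degree $k$, and no rate of convergence is needed. Here are two further consequences.

\begin{corollary}[proven in Section~\ref{sec:cor}]\label{cor:sums}
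Let $Y=A_0+\sum_jY_j$, where the $Y_j$ are independent, centered Hermitian matrices with $\|Y_j\|\leq R$ almost surely. Let $Z$ be the Gaussian matrix with the same mean and covariance, and define $r_k,\lambda_k$ from $Z$. Then Theorem~\ref{thm:main} holds for the spectrum of $Y$, with $\sigma_*+R$ in place of $\sigma_*$. In particular, it holds as stated when $g$ is replaced by a Rademacher sequence in (\ref{eq:defZ}).
\end{corollary}

\begin{corollary}[proven in Section~\ref{sec:cor}]\label{cor:free}
For all $\eps,\delta>0$ there is $C>0$ such that
$$\E\lmax(Z)\leq\lmax(Z_{\rm free})+\delta(\sigma+\|A_0\|)+C\,(v+d^\eps\sigma_*).$$
\end{corollary}

No function of $d$ multiplies $v$ in the last bound. When the weak variance is polynomially small, it therefore suffices that $v/\sigma\to0$, however slowly.

The proof moves the variance of $g$, in boundedly many steps, from a vector that is sampled to a vector that is only tested against polynomials. Each step uses a Khintchine inequality without a logarithm, whose constant we remove by applying it to a high power of $F$. To make this work, the constant must not depend on the power or on the degree of the test polynomials. We obtain such an inequality by showing that only exponentially many Wick pairings matter. The one non-classical result used for Theorems~\ref{thm:main} and~\ref{thm:poly} is the recent weak multiplicativity theorem for quantum channels \cite{Mult}, which we state in Section~\ref{sec:mult}.

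Two problems remain open. For fixed $\delta$, our degree $k$ is doubly exponential in $\eps^{-2}$, whereas the example in Section~\ref{sec:remarks} only requires $k$ to be of order $1/\eps$. What is the true dependence? Also, our results give no sharp information when $\sigma_*\geq d^{-o(1)}\sigma$. We do not know whether $\E\|X(g)\|$ can then be approximated within a constant factor in deterministic polynomial time.

\section{Preliminaries}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. The letters $g,y,z$, with or without indices, denote standard Gaussian vectors in $\R^n$, independent unless otherwise stated. Note that $\|X(x)\|\leq\sigma_*|x|$ for all $x\in\C^n$.

\subsection{Polynomials in Gaussian variables}

See \cite{Janson} for the standard facts in this subsection. Let $\Pi_k$ be the orthogonal projection, in Gaussian $L^2$, onto the polynomials of degree at most $k$. Thus $[F]_k=\Pi_kF\Pi_k$, viewed as an operator on $\sP_k$. We use the same notation for matrices of any size. On polynomials, multiplication by $g_i$ equals $\partial_i+\partial_i^*$, and
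\begin{equation}\label{eq:number}
\Pi_k\partial_i=\partial_i\Pi_{k+1},\qquad\sum_i\|\partial_i\psi\|_2^2\leq k\|\psi\|_2^2\quad(\psi\in\sP_k).
\end{equation}
It follows that $\|\sum_iA_i\partial_i\psi\|_2\leq\sigma\sqrt k\|\psi\|_2$ on $\sP_k$, and so
\begin{equation}\label{eq:crude}
\|[X]_k\|\leq2\sigma\sqrt k.
\end{equation}
Hypercontractivity gives
\begin{equation}\label{eq:hyper}
(\E|\psi|^4)^{1/2}\leq3^k\|\psi\|_2^2\quad(\psi\in\sP_k).
\end{equation}

\begin{proposition}\label{prop:basic}
Let $F$ be a polynomial whose values are Hermitian matrices.
\begin{enumerate}
\item[(a)] The extreme eigenvalues of $[F]_k$ do not change if we rotate the variables, or if we add variables on which $F$ does not depend.
\item[(b)] $\big\|\sum_i[\partial_iF]_k^2\big\|^{1/2}\leq2\sqrt{k+1}\,\|[F]_{k+1}\|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Rotations act unitarily on $\sP_k$. If variables are added, we expand in Hermite polynomials of the new variables. The compression becomes a direct sum of operators $[F]_j$ with $j\leq k$. One of these is $[F]_k$ and the others are compressions of it. This proves (a).

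For (b), the product rule and (\ref{eq:number}) show that
$$[\partial_iF]_k\psi=\partial_i\big([F]_{k+1}\psi\big)-[F]_k\,\partial_i\psi\quad(\psi\in\sP_k).$$
Take the $\ell^2$ norm over $i$ and apply (\ref{eq:number}) to each term.
\end{proof}

The Hermitian matrices form a real vector space of dimension $d^2$, so after a rotation $A_i=0$ for $i>d^2$. By (a), {\em we may assume from now on that $n\leq d^2$}.

We also need a standard decoupling inequality (cf.\ Kwapie\'n \cite{Kwapien}). Here $\nabla^m\Gamma[z_1,\dots,z_m]$ is the $m$-th derivative of $\Gamma$ in the directions $z_1,\dots,z_m$, and $0^0=1$.

\begin{proposition}\label{prop:decouple}
If $\Gamma$ is a polynomial on $\R^n$ with values in a normed space, and $T_m\equiv\E\nabla^m\Gamma(z)$, then
$$\E\|\Gamma(z)\|\leq\sum_{m\geq0}\frac{m^{m/2}}{m!}\,\E\|T_m[z_1,\dots,z_m]\|.$$
\end{proposition}
\begin{proof}
The Hermite expansion of $\Gamma$ is $\sum_mT_m[{:}z^{\otimes m}{:}]/m!$, where the colons denote the Wick product. Fix $m\geq1$ and realize $z$ as $(z_1+\dots+z_m)/\sqrt m$. For $a=(a_1+\dots+a_m)/\sqrt m$,
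$$\E\Big[\prod_{j}e^{(a_j,z_j)-|a_j|^2/2}\,\Big|\,z\Big]=e^{(a,z)-|a|^2/2}.$$
Comparing the terms that are linear in each $a_j$ gives ${:}z^{\otimes m}{:}=m^{m/2}\,\E[z_1\otimes\dots\otimes z_m\mid z]$. Now use the triangle and Jensen inequalities.
\end{proof}

\subsection{Words}\label{sec:words}

A {\em word} in the variables $y_1,\dots,y_q\in\R^n$ is an expression
$$U_0\,X(y_{j_1})\,U_1\cdots X(y_{j_m})\,U_m,$$
where the $U_j$ are fixed $d\times d$ matrices. Its degree is $m$ and its weight is $\prod_j\|U_j\|$. A {\em word polynomial} of degree at most $w$ and weight at most $\mu$ is a finite sum of words of degree at most $w$ whose weights add up to at most $\mu$. It is {\em Hermitian} if all its values are. Weights are submultiplicative. A directional derivative, with the direction as a new variable, multiplies the weight by at most $w$. If we freeze a variable $y_j$, the factors $X(y_j)$ become part of the fixed matrices.

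\subsection{Weak multiplicativity}\label{sec:mult}

A {\em quantum channel} is a completely positive, trace-preserving map $\Phi$ between matrix algebras. Let $\nu(\Phi)$ be the maximum of $\|\Phi(\rho)\|$ over all $\rho\succeq0$ with $\tr(\rho)=1$. Montanaro \cite{Montanaro} proved a weak form of multiplicativity of $\nu$ for random channels. It is now known \cite[eq.~(20) and Corollary 6.3, $p=\infty$]{Mult} that for {\em every} channel $\Phi$ and every $m\in\N$,
\begin{equation}\label{eq:mult}
\nu(\Phi^{\otimes m})\leq\nu(\Phi)^{m/2}.
\end{equation}
Any positive universal exponent in place of $1/2$ would serve our purposes.

\begin{proposition}\label{prop:tensor}
If $\sigma\leq1$, then for all $m$ and all $c\in(\C^n)^{\otimes m}$,
$$\Big\|\sum_{i_1,\dots,i_m}c_{i_1\dots i_m}\,A_{i_1}\otimes\dots\otimes A_{i_m}\Big\|\leq\sigma_*^{m/2}\,|c|.$$
\end{proposition}
\begin{proof}
We may assume $\sigma_*>0$. Take an integer $N\geq\sigma_*^{-2}$ and set
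$$\Phi(\rho)\equiv\Big(\sum_iA_i\rho A_i\Big)\oplus\tr\Big(\rho-\sum_iA_i^2\rho\Big)\frac{I_N}{N}.$$
This is a channel with $\nu(\Phi)=\sigma_*^2$. For unit vectors $u,u'\in(\C^d)^{\otimes m}$, we regard $u$ as a vector in the output space and obtain
$$\sum_{i_1,\dots,i_m}|(u,A_{i_1}\otimes\dots\otimes A_{i_m}u')|^2=(u,\Phi^{\otimes m}(u'u'^*)u)\leq\sigma_*^m$$
from (\ref{eq:mult}). The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:poly}}\label{sec:main}

Fix $\eps>0$. In Theorem~\ref{thm:poly} and in all the lemmas below we assume
\begin{equation}\label{eq:H}
\sigma\leq1,\qquad\sigma_*\leq d^{-\eps},\qquad n\leq d^2,
\end{equation}
and we set
$$b\equiv\lceil8/\eps\rceil,\qquad K\equiv2^{28b^2+1}.$$
The symbol $\negl$ stands for a function of $d$ that tends to zero faster than every power of $1/\ln d$. It may depend on $\eps$ and on other fixed numerical parameters, such as degrees, but not on the matrices involved. Such functions remain of this type after we multiply them by a power of $\ln d$ or take a fixed root.

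We start from the following inequality. What matters is that $K$ does not depend on $w$, although the matrices $B_i$ have size growing like a power of $d$ that does.

\begin{lemma}[proven in Section~\ref{sec:khintchine}]\label{lem:khintchine}
Fix $w\in\N$ and let $0\leq q\leq w$. Let $W(y_1,\dots,y_q,z)$ be a Hermitian word polynomial of degree at most $w$ and weight at most $\mu$, in which every word contains $X(z)$ exactly once. Let $Q=\Pi_{k_1}\otimes\dots\otimes\Pi_{k_q}$ act on functions of $y_1,\dots,y_q$, with all $k_j\leq w$, and write $QW(\cdot,z)Q=\sum_iz_iB_i$. Then
$$\E\Big\|\sum_iz_iB_i\Big\|\leq K\Big\|\sum_iB_i^2\Big\|^{1/2}+\mu\cdot\negl.$$
\end{lemma}

Let $\Pi_1$ act on functions of $z$. In the basis $1,z_1,\dots,z_n$, the compression of $W$ by $Q\otimes\Pi_1$ has the blocks $B_i$ in its first row and column, and zeros elsewhere. Therefore
\begin{equation}\label{eq:oneparticle}
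\Big\|\sum_iB_i^2\Big\|^{1/2}=\|(Q\otimes\Pi_1)\,W\,(Q\otimes\Pi_1)\|,
\end{equation}
which allows us to iterate the lemma. Taking $W=X(z)$ and using Gaussian concentration for the $\sigma_*$-Lipschitz function $\|X(\cdot)\|$, we also see that
\begin{equation}\label{eq:moments}
(\E\|X(g)\|^q)^{1/q}\leq K+1\quad\mbox{for each fixed $q$ and all large $d$.}
\end{equation}

\begin{proof}[ of Theorem~\ref{thm:poly}]
The gradient of $\lmax(F)$ has norm at most $w^2\sigma_*(1+\|X\|)^w$. By the Gaussian Poincar\'e inequality and (\ref{eq:moments}),
\begin{equation}\label{eq:var}
{\rm Var}\,\lmax(F(g))\leq\negl.
\end{equation}
For a unit vector $\psi\in\sP_k$ we have $\E(\psi,F\psi)\leq\E[\lmax(F)|\psi|^2]$. Cauchy--Schwarz, (\ref{eq:hyper}) and (\ref{eq:var}) now give, for each fixed $k$,
\begin{equation}\label{eq:easy}
\lmax([F]_k)\leq\E\lmax(F(g))+\negl.
\end{equation}
Applying this to $F$ and $-F$, and using (\ref{eq:moments}), we get
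\begin{equation}\label{eq:M}
\|[F]_k\|\leq M\equiv w(K+2)^w+1\quad\mbox{for each fixed $k$ and all large $d$.}
\end{equation}
Notice that $M$ does not depend on $k$.

It remains to reverse (\ref{eq:easy}). Put $\tilde F\equiv F+MI$, and for $0<t\leq1$ define
$$e(t,k)\equiv\E_g\big\|\big[\tilde F(\sqrt{1-t}\,g+\sqrt t\;\cdot\,)\big]_k\big\|.$$
Here $g$ is sampled and the compression is in the remaining variable. For small $t$ this is close to $\E\|\tilde F(g)\|$, whereas $e(1,k)=\|[\tilde F]_k\|$. The next lemma lets us multiply $t$ by a fixed factor at an arbitrarily small cost.

\begin{lemma}\label{lem:transfer}
Let $0<t<t'\leq1$ satisfy $1-t/t'\leq(4eK)^{-2}$. For each fixed $k\geq0$ and each fixed even $\ell\geq2$,
$$e(t,k)\leq(2e^{k/2})^{1/\ell}\;e(t',k+2w\ell)+\negl.$$
\end{lemma}

We postpone its proof and finish that of the theorem. Let $0<\eta<1$ and $x=\sqrt{1-\eta}\,g$. The matrix $\tilde F(x+\sqrt\eta\,y)$ has the law of $\tilde F(g)$, and compression to $\sP_0$ is averaging over $y$. We replace the factors of each word one at a time, and use H\"older's inequality and (\ref{eq:moments}), to obtain
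\begin{equation}\label{eq:start}
\E\|\tilde F(g)\|-e(\eta,0)\leq\E\|F(x+\sqrt\eta\,y)-F(x+\sqrt\eta\,y')\|\leq2wM\sqrt\eta.
\end{equation}

Choose $\eta=t_0<\dots<t_J=1$ such that consecutive terms satisfy the hypothesis of Lemma~\ref{lem:transfer}. The number $J$ depends only on $\eta$ and $K$. Set $k_0=0$. Given $k_j$, choose an even $\ell_j$ with
$$(2e^{k_j/2})^{1/\ell_j}\leq(1+\eta)^{1/J},$$
and set $k_{j+1}=k_j+2w\ell_j$. Then $k\equiv k_J$ depends only on $\eps$, $\eta$ and $w$. Applying the lemma $J$ times gives
$$e(\eta,0)\leq(1+\eta)\|[\tilde F]_k\|+\negl.$$
By (\ref{eq:M}), $\|[\tilde F]_k\|=\lmax([F]_k)+M\leq2M$. Since $\lmax(F)+M\leq\|\tilde F\|$, we conclude from (\ref{eq:start}) that
$$\E\lmax(F(g))\leq\lmax([F]_k)+2M\eta+2wM\sqrt\eta+\negl.$$
Choose $\eta$ small and then $d_0$ large. The theorem follows from this inequality, (\ref{eq:var}) and (\ref{eq:easy}).
\end{proof}

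\begin{proof}[ of Lemma~\ref{lem:transfer}]
Put $\theta\equiv\sqrt{1-t/t'}$, so that $2eK\theta\leq1/2$. Let
$$H(u)\equiv\tilde F(\sqrt{1-t'}\,g+\sqrt{t'}\,u).$$
Then
$$e(t,k)=\E_{g,z}\big\|[H(\sqrt{1-\theta^2}\;\cdot\,+\theta z)]_k\big\|,\qquad e(t',k')=\E_g\|[H]_{k'}\|.$$
We freeze $g$ and put $\xi\equiv1+\|X(g)\|$. The power $G\equiv H^\ell$ is a Hermitian word polynomial of degree at most $w\ell$ and weight at most $(w+M)^\ell\xi^{w\ell}$. Define
$$\Gamma(z)\equiv[G(\sqrt{1-\theta^2}\;\cdot\,+\theta z)]_k.$$
Since $\ell$ is even, Jensen's inequality for the spectral measure of a unit vector in $\sP_k$ shows that
\begin{equation}\label{eq:power}
\big\|[H(\sqrt{1-\theta^2}\;\cdot\,+\theta z)]_k\big\|^\ell\leq\|\Gamma(z)\|.
\end{equation}

We estimate $\E_z\|\Gamma(z)\|$ by Proposition~\ref{prop:decouple}. For $0\leq m\leq w\ell$, let
$$W_m(u,z_1,\dots,z_m)\equiv\nabla^mG(u)[z_1,\dots,z_m].$$
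Substitute $u=\sqrt{1-\theta^2}\,y+\theta z$ and regard $W_m$ as a function of $(y,z)$. The operator $T_m[z_1,\dots,z_m]$ is $\theta^m$ times the compression of this function to the polynomials of degree at most $k$ in $y$ alone. These form a subspace of the polynomials of degree at most $k$ in $(y,z)$. Proposition~\ref{prop:basic}(a) therefore gives
\begin{equation}\label{eq:Tm}
\|T_m[z_1,\dots,z_m]\|\leq\theta^m\,\|[W_m(\cdot,z_1,\dots,z_m)]_k\|.
\end{equation}

Next we apply Lemma~\ref{lem:khintchine} once for each of $z_1,\dots,z_m$, as in the iterated Khintchine inequality of Haagerup and Pisier \cite{HP}. In step $j$, the variables $z_{j+1},\dots,z_m$ are frozen and $Q=\Pi_k\otimes\Pi_1^{\otimes(j-1)}$ acts on $u,z_1,\dots,z_{j-1}$. The weight is at most a constant times $\xi^{w\ell}\prod_{i>j}\|X(z_i)\|$. By (\ref{eq:oneparticle}) and (\ref{eq:moments}), the result is
\begin{equation}\label{eq:iterated}
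\E\|[W_m(\cdot,z_1,\dots,z_m)]_k\|\leq K^mN(m,k)+\xi^{w\ell}\,\negl,
\end{equation}
where $N(m,k)$ is the norm of the compression of $W_m$ by $\Pi_k\otimes\Pi_1^{\otimes m}$.

To bound $N(m,k)$, apply Proposition~\ref{prop:basic}(b) to the matrix polynomial
$$u\mapsto\Pi_1^{\otimes(m-1)}\,W_{m-1}(u,\cdot)\,\Pi_1^{\otimes(m-1)}.$$
In view of (\ref{eq:oneparticle}), it gives $N(m,k)\leq2\sqrt{k+1}\,N(m-1,k+1)$. Hence
$$N(m,k)\leq2^m(k+m)^{m/2}\|[G]_{k+m}\|\leq2^mm^{m/2}e^{k/2}\,\|[H]_{k+2w\ell}\|^\ell.$$
The last step uses $(1+k/m)^m\leq e^k$, together with the fact that $H^j\psi\in\sP_{k+2w\ell}$ whenever $\psi\in\sP_{k+m}$ and $j\leq\ell$.

We insert this bound, (\ref{eq:Tm}) and (\ref{eq:iterated}) into Proposition~\ref{prop:decouple}. Since $m^m/m!\leq e^m$,
$$\E_z\|\Gamma(z)\|\leq e^{k/2}\,\|[H]_{k+2w\ell}\|^\ell\sum_{m\geq0}(2eK\theta)^m+\xi^{w\ell}\,\negl.$$
The series is at most $2$, whatever the value of $\ell$. By (\ref{eq:power}) and Jensen's inequality,
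$$\E_z\big\|[H(\sqrt{1-\theta^2}\;\cdot\,+\theta z)]_k\big\|\leq(2e^{k/2})^{1/\ell}\|[H]_{k+2w\ell}\|+\xi^w\,\negl.$$
Averaging over $g$ proves the lemma.
\end{proof}

\begin{proof}[ of Theorem~\ref{thm:main}]
By scaling we may assume $\sigma+\|A_0\|=1$. We first treat the case in which $\sigma_*\leq d^{-\eps/2}$ and $d\geq d_0$, where $d_0$ will depend on $\eps$ and $\delta$. For $(\alpha,\beta)\in[-2,2]^2$, the word polynomial $F_{\alpha\beta}\equiv\alpha Z^2+\beta Z$ has degree and weight at most $12$. Let
$$\zeta\equiv\max_{\alpha,\beta}\big|\lmin(F_{\alpha\beta})-\lmin([F_{\alpha\beta}]_k)\big|.$$
The function being maximized is Lipschitz with constant $\|Z\|^2+\|Z\|+\|[Z^2]_k\|+\|[Z]_k\|$. By (\ref{eq:moments}) and (\ref{eq:M}), for large $d$ this constant has expectation at most some $L$ that depends only on $\eps$. Take an $\eta$-net $\mathcal N$ of the square. Apply Theorem~\ref{thm:poly}, with exponent $\eps/2$ and accuracy $\eta/|\mathcal N|$, to $-F_{\alpha\beta}$ at each point of the net. This fixes $k$ and $d_0$, and gives $\E\zeta\leq(1+L)\eta$.

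Write $r(\lambda)\equiv\dist(\lambda,\spec(Z))$. We have $r(\lambda)^2=\lmin((Z-\lambda)^2)$ and $r_k(\lambda)^2=\lmin([(Z-\lambda)^2]_k)$. The choice $(\alpha,\beta)=(1,-2\lambda)/(1+|\lambda|)$ shows that
$$|r(\lambda)^2-r_k(\lambda)^2|\leq(1+|\lambda|)\,\zeta.$$
If $|\lambda|\geq2L+1$, then $r_k(\lambda)\geq|\lambda|-\|[Z]_k\|\geq(1+|\lambda|)/2$, and so $|r(\lambda)-r_k(\lambda)|\leq2\zeta$. For all other $\lambda$ we have $|r(\lambda)-r_k(\lambda)|\leq\sqrt{(2L+2)\zeta}$. Thus $\E\sup_\lambda|r-r_k|\leq\delta$ once $\eta$ is small enough in terms of $\delta$ and $L$.

In the remaining cases we compare both $r$ and $r_k$ with $\dist(\cdot,\spec(A_0))$. By (\ref{eq:nck}) and (\ref{eq:crude}),
$$\E\sup_\lambda|r-r_k|\leq\E\|X(g)\|+\|[X]_{k+1}\|\leq\big(\sqrt{2\ln(2d)}+c+2\sqrt{k+1}\big)\sigma.$$
If $\sigma_*>d^{-\eps/2}$, then $\sigma\leq d^{\eps/2}\sigma_*$. If $d<d_0$, then $\sigma\leq\sqrt{d_0}\,\sigma_*$. Either way, the right-hand side is at most $Cd^\eps\sigma_*$.

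Finally, as $\lambda\to+\infty$ we have $r(\lambda)=\lambda-\lmax(Z)$ and $r_k(\lambda)=\lambda-\lambda_k+o(1)$. Hence $|\lmax(Z)-\lambda_k|\leq\sup_\lambda|r-r_k|$.
\end{proof}

\subsection{Remarks on the form of the theorem}\label{sec:remarks}

The factor $d^\eps$ cannot be improved. Consider a tensor sum of the kind used in \cite[Section 8]{BBvH},
$$Z=\sum_{j=1}^mI^{\otimes(j-1)}\otimes G_j\otimes I^{\otimes(m-j)},$$
where the $G_j$ are independent $N\times N$ GUE matrices with $\E G_j^2=I$. Here $d=N^m$, $\sigma^2=m$ and $\sigma_*^2\leq m/N$. As $N\to\infty$, $\lmax(Z)\to2m$, while $\lambda_k\leq2\sqrt{mk}$ by (\ref{eq:crude}). Given $k\geq1$, take $m=4k$. The difference is then asymptotically at least $2\sigma$, although $d^{o(1)}\sigma_*\to0$. The same computation shows that $k$ must be at least of order $1/\eps$ when $\delta\leq1$. Note also that $\lmax(Z_{\rm free})=2\sqrt m$, so Theorem~\ref{thm:main} covers matrices for which the free model gives the wrong answer.

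One might hope to replace $\lambda_k$ by a moment of bounded order, such as $\|\E Z^{2k}\|^{1/2k}$. This is not possible. For $g\in\R^N$, define $Y:\C^N\to\C^N\otimes\C^N$ and $Z$ by
$$Yu\equiv\frac{g\otimes u+u\otimes g}{\sqrt{2N}},\qquad Z\equiv\begin{pmatrix}0&Y^*\\Y&0\end{pmatrix}.$$
Then $\sigma\to1$, $\sigma_*^2\leq2/N$ and $Y^*Y=(|g|^2I+gg^*)/N$, so $\|Z\|\to\sqrt2$. On the other hand, rotation invariance shows that $\E(Y^*Y)^k=(1+o(1))I$ and $\|\E(YY^*)^k\|=O(1/N)$ for each fixed $k$. Thus $\|\E Z^{2k}\|\to1$, and every moment of bounded order misses the outlier. The quadratic test vector $\psi=(g/\sqrt N,\,g\otimes g/N)$ detects it.

\section{A Khintchine inequality for compressed words}\label{sec:khintchine}

We now prove Lemma~\ref{lem:khintchine}, still assuming (\ref{eq:H}). The pairs of a pairing $\pi$ of $\{1,\dots,p\}$ will be called {\em chords}. Attach an independent Gaussian vector $z_e$ to each chord $e$, and let $e(j)$ be the chord that contains $j$. Two intervals are {\em linked} if some chord has an endpoint in each. The key fact is that pairings with many linked pairs of intervals contribute very little.

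\begin{lemma}\label{lem:dense}
Suppose that $\{1,\dots,p\}$ is partitioned into $I$ intervals, and that $E$ unordered pairs of distinct intervals are linked by $\pi$. Let $\Lambda^2\equiv\max\{1,\E\|X(g)\|^2\}$. Then for all $d\times d$ matrices $V_0,\dots,V_p$,
$$\big|\E\,\tr\big(V_0X(z_{e(1)})V_1\cdots X(z_{e(p)})V_p\big)\big|\leq\Lambda^p\,d^{\,2I-E/(2b^2)}\prod_j\|V_j\|.$$
\end{lemma}

We first show how this implies Lemma~\ref{lem:khintchine}.

\begin{proof}[ of Lemma~\ref{lem:khintchine}]
Assume $d\geq2$ and write $B(z)\equiv\sum_iz_iB_i$. These Hermitian matrices have size $D\leq d(n+1)^{w^2}\leq d^{4w^2}$. Let $p=2^t$ be the least power of two with $p\geq4w^2\log_2d$, so that $D^{1/p}\leq2$ and $t=O(\ln\ln d)$. By Wick's formula,
\begin{equation}\label{eq:wick}
(\E\|B(z)\|)^p\leq\E\,\tr B(z)^p=\sum_\pi m(\pi),\quad m(\pi)\equiv\E\,\tr\big(B(z_{e(1)})\cdots B(z_{e(p)})\big).
\end{equation}
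For $0\leq j\leq t$, cut $\{1,\dots,p\}$ into $2^j$ intervals of equal length. Let $E_j$ be the number of linked pairs of distinct intervals at this level. Call $\pi$ {\em sparse} if
$$E_j\leq2b^2\,(2^{j+1}+p/t)\quad\mbox{for all }j<t.$$

{\em Sparse pairings.} We count these by the halving argument of Klazar \cite{Klazar}. Let $S_j$ be the set of linked pairs at level $j$, now including the pairs formed by an interval with itself. Then $|S_j|\leq s_j\equiv2^j+2b^2(2^{j+1}+p/t)$ for $j<t$. Each element of $S_{j+1}$ is one of the at most four pairs of halves of an element of $S_j$. Given $S_j$, there are thus at most $16^{s_j}$ choices for $S_{j+1}$. The set $S_0$ is fixed, $S_t$ determines $\pi$, and $\sum_{j<t}s_j\leq7b^2p$. So there are at most $2^{28b^2p}$ sparse pairings.

Every pairing satisfies Buchholz's bound \cite{Buchholz}
$$|m(\pi)|\leq D\,\Big\|\sum_iB_i^2\Big\|^{p/2}.$$
Indeed, give each chord its own copy of $\C^n$. The matrix $\E\,B(z_{e(1)})\cdots B(z_{e(p)})$ is a product of $p$ operators: the row $(B_1,\dots,B_n)$ at each left endpoint and the corresponding column at each right endpoint, tensored with identities. Each of these has norm $\|\sum_iB_i^2\|^{1/2}$. The sparse pairings therefore contribute at most $K^p\|\sum_iB_i^2\|^{p/2}$ to (\ref{eq:wick}).

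{\em The other pairings.} To use Lemma~\ref{lem:dense} we must return to matrices of size $d$. For $0\leq\theta\leq1$, the Mehler operator
$$f\mapsto\E_{y'}f(\theta\,\cdot\,+\sqrt{1-\theta^2}\,y')$$
is a Markov operator that preserves the Gaussian measure and multiplies Hermite polynomials of degree $j$ by $\theta^j$. Take $2w+1$ fixed distinct values of $\theta$ and invert the Vandermonde matrix. This expresses $\Pi_k$, on polynomials of degree at most $2w$, as a linear combination of Mehler operators with coefficients that depend only on $k$ and $w$. Taking tensor products, we get
\begin{equation}\label{eq:mehler}
Q=\sum_ac_aP_a,\qquad\sum_a|c_a|\leq C_w,
\end{equation}
on polynomials of degree at most $2w$ in each $y_j$. The $P_a$ are Markov operators that preserve the law of $y=(y_1,\dots,y_q)$.

Let $h$ run over a real orthonormal basis of the scalar polynomials in the range of $Q$, and put $W_j\equiv W(\cdot,z_{e(j)})$. Then
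$$\tr\big(B(z_{e(1)})\cdots B(z_{e(p)})\big)=\sum_h\E_y\big[h\;\tr(W_1QW_2Q\cdots QW_ph)\big].$$
Each $Q$ here acts on a polynomial of degree at most $2w$ in each $y_j$, so we may substitute (\ref{eq:mehler}) and expand. We find that $m(\pi)$ is a linear combination, with coefficients of total modulus at most $DC_w^p$, of terms
\begin{equation}\label{eq:chain}
\E\Big[h(y^1)h(y^p)\,\tr\big(W(y^1,z_{e(1)})\cdots W(y^p,z_{e(p)})\big)\Big].
\end{equation}
In each term, $y^1,\dots,y^p$ is a Markov chain independent of the $z_e$, and every $y^j$ has the law of $y$.

Condition on the chain and expand each $W$ into words. If $\pi$ is not sparse, Lemma~\ref{lem:dense} applies at some level with $2I-E/(2b^2)\leq-p/t$. The conditional expectation of the trace is then at most
$$\Lambda^p\,d^{-p/t}\,\mu^p\prod_{j=1}^p\xi_j^w,\qquad\xi_j\equiv1+\sum_{i\leq q}\|X(y^j_i)\|,$$
in modulus. By H\"older's inequality and (\ref{eq:hyper}), the modulus of (\ref{eq:chain}) is at most $3^{w^2}(\E\xi_1^{2wp})^{1/2}\Lambda^pd^{-p/t}\mu^p$. There are at most $p^{p/2}$ pairings, and $p=O(\ln d)$. Using (\ref{eq:nck}) to bound $\Lambda$ and the moment of $\xi_1$, we see that the pairings that are not sparse contribute at most
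$$\big(\mu\,C'(\ln d)^{C'}d^{-1/t}\big)^p=(\mu\cdot\negl)^p$$
to (\ref{eq:wick}), where $C'$ depends only on $w$. Taking $p$-th roots proves the lemma.
\end{proof}

\begin{proof}[ of Lemma~\ref{lem:dense}]
We first select a well-ordered family of chords. Choose one chord for each of the $E$ linked pairs. Color the intervals red and blue so that at least $E/2$ of the chosen chords join different colors, and keep only these chords.

Cut each red interval into consecutive pieces that contain exactly $b^2$ endpoints of kept chords, with at most one piece left over. Let $P$ be the total number of full pieces. Then
$$P\geq\frac{E}{2b^2}-I,$$
and the refined partition has at most $I+P$ parts.

The $b^2$ kept chords of a full piece end in distinct blue intervals. By the Erd\H os--Szekeres theorem, some $b$ of them, read from left to right in the piece, end in a monotone sequence of blue intervals. One of the two directions occurs for at least $P/2$ pieces. Call the corresponding chords of those pieces {\em good}, and number the blue intervals $J_1,\dots,J_r$ in that direction. There are at least $bP/2$ good chords. In every red piece, the good chords go to blue intervals with strictly increasing indices.

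Freeze $z_e$ for all chords that are not good. We call the resulting matrices $X(z_e)$, together with the $V_j$, the {\em frozen} factors. Insert the standard basis of $\C^d$ at each boundary of the refined partition. The trace becomes a sum of at most $d^{I+P}$ terms. Each term is a product, over the parts, of one entry of the product of the matrices in that part. Averaging over a good $z_e$ replaces both copies of $X(z_e)$ by $A_{i_e}$, summed over $i_e$.

Fix one term. If $m_a$ good chords end in $J_a$, the entry coming from $J_a$ is a tensor $c^{(a)}\in(\C^n)^{\otimes m_a}$ in their indices. Since $\sum_i|A_iu|^2\leq|u|^2$ for all $u$, the norm $|c^{(a)}|$ is at most the product of the norms of the frozen factors in $J_a$.

The product of the entries coming from the red pieces is a single entry of a tensor product, with one copy of $\C^d$ for each red piece. By the ordering of the good chords, this tensor product factors as
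$$T_0\,\mathcal A_1\,T_1\cdots\mathcal A_r\,T_r.$$
Here the $T_a$ collect the frozen factors, each of which is used once. The operator $\mathcal A_a$ applies $A_{i_e}$, for each good chord $e$ that ends in $J_a$, to the copy of $\C^d$ of the piece where $e$ starts. These $m_a$ copies are distinct. The indices of these chords appear only in $\mathcal A_a$ and in $c^{(a)}$. Summing over them replaces $\mathcal A_a$ by an operator of norm at most $\sigma_*^{m_a/2}|c^{(a)}|$, by Proposition~\ref{prop:tensor}.

Since $\sum_am_a\geq bP/2$, each term is at most $\sigma_*^{bP/4}$ times the product of the norms of all frozen factors. The expectation of that product is at most $\Lambda^p\prod_j\|V_j\|$. Finally, $b\geq8/\eps$ gives
$$d^{I+P}\sigma_*^{bP/4}\leq d^{I-P}\leq d^{\,2I-E/(2b^2)}.$$
\end{proof}

\section{Independent sums and the free model}\label{sec:cor}

\begin{proof}[ of Corollary~\ref{cor:sums}]
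Take $Y$ and $Z$ independent, and let $\Delta$ be the Hausdorff distance between their spectra. The spectrum universality theorem of Brailovskaya and van Handel \cite{BvH} states that, for a universal $C_0$ and all $t\geq0$,
$$\mathbb P\Big(\Delta>C_0\big(\sigma_*t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt\big)\Big)\leq d\,e^{-t}.$$
Integrating and using Young's inequality, we get $\E\Delta\leq\delta\sigma/2+C_\delta(\sigma_*+R)\ln^2(2d)$. Moreover,
$$\sup_\lambda|\dist(\lambda,\spec(Y))-\dist(\lambda,\spec(Z))|\leq\Delta.$$
It remains to apply Theorem~\ref{thm:main} to $Z$ with $\delta/2$. For a Rademacher series one can take $R=\max_i\|A_i\|\leq\sigma_*$.
\end{proof}

\begin{proof}[ of Corollary~\ref{cor:free}]
By Theorem~\ref{thm:main}, it is enough to show that
\begin{equation}\label{eq:freebound}
\lambda_k\leq\lmax(Z_{\rm free})+2v\sqrt k.
\end{equation}
We follow the computation in \cite{BKNPW}. It uses Lehner's formula \cite{Lehner},
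$$\lmax(Z_{\rm free})=\inf_{S\succ0}\lmax\Big(A_0+S^{-1}+\sum_iA_iSA_i\Big),$$
and the inequality \cite[Lemma 4.7]{BKNPW}
\begin{equation}\label{eq:exchange}
\Big|\sum_{i,j}(u_j,A_iSA_ju_i)\Big|\leq v^2\|S\|\sum_i|u_i|^2\quad(S\succ0,\ u_i\in\C^d).
\end{equation}

Let $\psi\in\sP_k$ be a unit vector and put $\phi\equiv\sum_iA_i\partial_i^*\psi$. For $S\succ0$,
$$\E(\psi,X\psi)=2\,{\rm Re}\,\E(\psi,\phi)\leq\E(\psi,S^{-1}\psi)+\E(\phi,S\phi).$$
Since $\partial_i\partial_j^*=\delta_{ij}+\partial_j^*\partial_i$,
$$\E(\phi,S\phi)=\sum_i\E(\psi,A_iSA_i\psi)+\sum_{i,j}\E(\partial_j\psi,A_iSA_j\partial_i\psi).$$
The last sum is at most $kv^2\|S\|$, by (\ref{eq:exchange}) and (\ref{eq:number}). For $\eta>0$, apply these bounds with $(S^{-1}+\eta I)^{-1}$ in place of $S$. This matrix is at most $S$ in the positive-semidefinite order and has norm at most $1/\eta$. We obtain
$$\lambda_k\leq\lmax\Big(A_0+S^{-1}+\sum_iA_iSA_i\Big)+\eta+\frac{kv^2}{\eta}.$$
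Optimizing over $S$ and $\eta$ gives (\ref{eq:freebound}).
\end{proof}

\end{document}
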